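\documentclass[leqno]{amsart}
\usepackage{amssymb}
\DeclareMathOperator{\ad}{ad}
\def\Z{{\mathbb Z}}
\def\D{\mathcal D}
\def\s{\mathfrak s}

\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\newtheorem{lm}{Lemma}[section]
\newtheorem{thm}[lm]{Theorem}
\newtheorem{cor}[lm]{Corollary}
\newtheorem{rem}[lm]{Remark}

\begin{document}
\title{Just infinite Lie algebras with a polynomial identity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a just infinite graded Lie algebra over a field of positive characteristic satisfies a polynomial identity if and only if it coincides in large degrees with a loop algebra of a finite-dimensional Lie algebra. It follows that a finitely generated graded Lie algebra of positive characteristic with an identity is nilpotent as soon as its finite-dimensional quotients are. This strengthens Zelmanov's theorem on Lie algebras with identity.
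\end{abstract}

\maketitle

\section{Preliminaries.}
The purpose of this paper is to describe the just infinite graded Lie algebras of positive characteristic which satisfy a polynomial identity.

For associative algebras an identity leads to finite dimension over a field of scalars. The basic result is Kaplansky's theorem on primitive algebras~\cite{K}, and the solution of the Kurosh problem for algebras with identity can be derived from it. For Lie algebras the Kurosh-type statement is Zelmanov's theorem~\cite[Theorem~1.1]{Z2}: a finitely generated Lie algebra with an identity is nilpotent if all commutators in its generators are ad-nilpotent. It implies the solution of the restricted Burnside problem for $p$-groups. Zelmanov reduces the proof to graded just infinite algebras and then uses divided polynomials, sandwiches, and the structure theory of Jordan algebras. His argument starts from ad-nilpotent elements, so it leaves open what a just infinite algebra with an identity looks like in general.

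This question is the graded Lie counterpart of Zelmanov's conjecture that a just infinite pro-$p$ group with a pro-$p$ identity is analytic~\cite{Z1}. Just infinite graded Lie algebras have been studied under the assumption of finite width by Shalev and Zelmanov~\cite{SZ}, and under the assumption of periodicity by Gavioli, Monti, and Scoppola~\cite{GMS}. Razmyslov's structure theory~\cite{Ra} assumes the Capelli identities. We allow an arbitrary identity and impose no condition on growth or ad-nilpotency.

\begin{theorema}
Let $L=\bigoplus_{n\geq1}L_n$ be a just infinite graded Lie algebra over a field of characteristic $p>0$. The following conditions are equivalent:
\begin{itemize}
\item[(i)] $L$ satisfies a nontrivial polynomial identity;
\item[(ii)] for some $k$ there is a nonzero homogeneous $L$-module homomorphism $L_{\geq k}\to L$ of positive degree;
\item[(iii)] for some $k$ and some finite-dimensional $\Z/m$-graded Lie algebra $\s$ there is a graded isomorphism $L_{\geq k}\simeq\bigoplus_{n\geq k}\s_{n\bmod m}\otimes t^n$.
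\end{itemize}
In particular, an identity forces the sequence $\dim L_n$ to be eventually periodic.
\end{theorema}

The plan of the paper is the following. Section~\ref{sn2} collects the facts we need about just infinite algebras and about codimensions of identities.

In Section~\ref{sn3} we introduce sandwich tensors, which replace the sandwich elements of Kostrikin~\cite{Ko}, and produce them by counting dimensions.

Section~\ref{sn4} contains the proof of Theorem~A. Assuming that (ii) fails, we use sandwich tensors to find a large ideal of the multiplication algebra of $L$ which satisfies an associative identity. Kaplansky's argument then gives a contradiction.

In Section~\ref{sn5} we deduce a nilpotency criterion.

\begin{theoremb}
Let $L$ be a finitely generated graded Lie algebra over a field of positive characteristic which satisfies a nontrivial polynomial identity. If $L$ is not nilpotent, then some finite-dimensional quotient of $L$ is not nilpotent.
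\end{theoremb}

Zelmanov's theorem is not used in the proofs. In positive characteristic it is a consequence of Theorem~B.

The base field is denoted by $F$. A graded Lie algebra always means $L=\bigoplus_{n\geq1}L_n$ with all $L_n$ finite-dimensional. The characteristic of $F$ is arbitrary until Section~\ref{sn4}.

\section{Just infinite algebras and their identities}\label{sn2}
Here we fix the notation and prove several auxiliary facts. The methods of this section are classical.

\subsection{Just infinite algebras}
A graded Lie algebra $L$ is {\it just infinite} if it is infinite-dimensional and each of its nonzero graded ideals has finite codimension. In other words, each such ideal contains a {\it tail} $L_{\geq k}=\bigoplus_{n\geq k}L_n$. We write $L_{<k}=\bigoplus_{n<k}L_n$. In Sections~\ref{sn2}--\ref{sn4} the algebra $L$ is just infinite.

Clearly $L$ has no nonzero finite-dimensional graded ideal, so its center is zero. We identify $x\in L$ with $\ad x$ and let $A$ be the unital associative algebra generated by these operators. It is graded. The product in $A$ is denoted by juxtaposition, and $w(m)$ is the value of an operator $w$ at $m\in L$. Let $P_s\subseteq A$ be the span of the products of at most $s$ elements of $L$. The factors of a product of $s+1$ elements of $L$ can be permuted modulo $P_s$.

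A nonabelian tail $I$ is a finitely generated Lie algebra, because $I/[I,I]$ is finite-dimensional. If no tail is abelian, then every tail has zero centralizer in $L$, since this centralizer is a graded ideal.

We call $L$ {\it periodic} if it satisfies condition (ii) of Theorem~A.

\begin{lm}\label{schur}
Let $\theta$ be a nonzero homogeneous $L$-module homomorphism from a tail of $L$ to $L$.
\begin{itemize}
\item[(i)] If $L$ is not periodic, then $\deg\theta=0$.
\item[(ii)] If $\deg\theta=0$ and $F$ is algebraically closed, then $\theta$ is a scalar.
\item[(iii)] If $\deg\theta=m>0$, then for large $k$ the tail $I=L_{\geq k}$ is a free $F[\theta]$-module of finite rank, and condition {\rm(iii)} of Theorem~A holds with $\s=I/(\theta-1)I$.
\end{itemize}
\end{lm}

\begin{proof}
The kernel and the image of $\theta$ are graded ideals. The image is nonzero, so it contains a tail. Thus the kernel has infinite codimension and is zero. If $\deg\theta\neq0$, then $\theta$ or a restriction of $\theta^{-1}$ has positive degree, which proves (i).

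In case (ii) let $\lambda$ be an eigenvalue of $\theta$ on a nonzero homogeneous component. The map $\theta-\lambda$ is not injective, and so it is zero.

In case (iii) choose $k$ such that $\theta:L_n\to L_{n+m}$ is bijective for all $n\geq k$. A basis of $L_k\oplus\dots\oplus L_{k+m-1}$ is then an $F[\theta]$-basis of $I$. The subspace $(\theta-1)I$ is an ideal of $L$, the algebra $\s$ is $\Z/m$-graded, and the natural map $L_n\to\s_{n\bmod m}$, $x\mapsto\bar x$, is bijective for $n\geq k$. The required isomorphism sends $x\in L_n$ to $\bar x\otimes t^n$.
\end{proof}

\subsection{Density}
The next two lemmas adapt the Jacobson density theorem and the usual proof of Kaplansky's theorem to our setting. Let $L(d)$ be the adjoint module with all degrees raised by $d$.

\begin{lm}\label{dense}
Assume that $L$ is not periodic. Let $M$ be a graded submodule of $L(d_1)\oplus\dots\oplus L(d_s)$, and let $\pi_1,\dots,\pi_s:M\to L$ be the projections. Then $M$ has finite codimension in each of the following cases:
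\begin{itemize}
\item[(a)] the $d_i$ are distinct and all $\pi_i$ are nonzero;
\item[(b)] $F$ is algebraically closed, all $d_i=0$, and the $\pi_i$ are linearly independent.
\end{itemize}
\end{lm}

\begin{proof}
For $s=1$ this is the definition of a just infinite algebra. Let $s>1$. By induction the image $M'$ of $\pi'=(\pi_1,\dots,\pi_{s-1})$ has finite codimension. If $M\cap L(d_s)\neq0$, then this intersection has finite codimension in $L(d_s)$ and we are done.

Otherwise $\pi_s=\varphi\pi'$ for a degree-preserving homomorphism $\varphi:M'\to L(d_s)$. On a tail of the $i$th summand $\varphi$ is a homomorphism to $L$ of degree $d_i-d_s$. By Lemma~\ref{schur} it is multiplication by a scalar $\lambda_i$, with $\lambda_i=0$ in case (a). Hence $\pi_s-\sum_{i<s}\lambda_i\pi_i$ vanishes on $M$ in all large degrees. Its image is a finite-dimensional graded ideal, so it is zero. This contradicts the assumption.
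\end{proof}

\begin{lm}\label{kap}
Let $W\subseteq A_{\geq1}$ be a graded left ideal of $A$ such that $W(m)\neq0$ for each nonzero $m\in L$. Suppose that all values on $W$ of some nonzero multilinear associative polynomial $g$ annihilate a fixed tail of $L$. Then $L$ is periodic.
\end{lm}

\begin{proof}
Assume the contrary. We may suppose that $x_n\cdots x_1$ occurs in $g(x_1,\dots,x_n)$ with coefficient $1$. Take a nonzero homogeneous element $m_0$ of the given tail.

Suppose that nonzero homogeneous elements $m_0,\dots,m_{j-1}$ of increasing degrees have been chosen. Lemma~\ref{dense}(a) applies to the submodule
$$\{(w(m_0),\dots,w(m_{j-1})):w\in W\}\subseteq\bigoplus_i L(-\deg m_i).$$
It gives a homogeneous $w_j\in W$ which annihilates $m_0,\dots,m_{j-2}$ and for which $m_j=w_j(m_{j-1})$ is nonzero.

The only product of $w_1,\dots,w_n$, each taken once, that does not annihilate $m_0$ is $w_n\cdots w_1$. So $g(w_1,\dots,w_n)(m_0)=m_n\neq0$, a contradiction.
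\end{proof}

\subsection{Codimensions}
For the rest of this section and in Section~\ref{sn3} we assume that $L$ satisfies a nontrivial identity. By linearization it satisfies a multilinear one.

Let $c_N$ be the dimension of the space of multilinear Lie polynomials of degree $N$ modulo the identities of $L$. A multilinear Lie polynomial in $x_0,\dots,x_N$ has a unique expression $g(\ad x_1,\dots,\ad x_N)(x_0)$, where $g$ is multilinear and associative. Thus $c_{N+1}$ is also the codimension of the space of those $g$ which vanish on $L\subseteq A$.

The following bound is due to Grishkov~\cite{G} and Razmyslov~\cite{Ra}; see also Petrogradsky's survey~\cite[Theorems~10 and~11]{P}. We include a proof for completeness.

\begin{lm}\label{codim}
For every $C>0$ one has $C^Nc_{N+1}<N!$ for all large $N$.
\end{lm}

\begin{proof}
For some $n$ the elements of $L\subseteq A$ satisfy an identity
\begin{equation}\label{id}
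x_1\cdots x_n=\sum_{1\neq\sigma\in S_n}\alpha_\sigma x_{\sigma(1)}\cdots x_{\sigma(n)}.
\end{equation}
Order the multilinear words lexicographically, and call a word a {\it block} if its first letter is its largest. The left-normed commutator of the letters of a block $w$ equals $w$ plus a combination of smaller words. Substituting such commutators in~(\ref{id}), we see that a word containing $n$ consecutive blocks with decreasing first letters is a combination of smaller words modulo identities. So $c_{N+1}\leq e_n(N)$, where $e_k(N)$ is the number of orderings of $N$ letters that contain no $k$ such blocks.

Put $E_k(z)=\sum_N e_k(N)z^N/N!$, so that $E_1=1$. Let $k\geq2$, and cut a word counted by $E_k$ in front of each letter that exceeds all the preceding ones. We obtain a set of blocks which determines the word.

If $xw$ is one of these blocks and $x$ is its first letter, then $w$ is counted by $E_{k-1}$. Indeed, if $w=w'w_2\cdots w_kw''$ for blocks $w_i$ with decreasing first letters, then $xw',w_2,\dots,w_k$ is a forbidden sequence. Therefore $E_k\leq\exp\int_0^zE_{k-1}$ coefficientwise. By induction every $E_k$ is an entire function, and the lemma follows.
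\end{proof}

We apply this bound by means of a variant of Regev's counting argument~\cite{Re}.

\begin{lm}\label{count}
Let $u_1,\dots,u_r\in A$ be products, possibly empty, of elements of $L$. For large $N$ there are scalars $\lambda_\sigma$, $\sigma\in S_N$, not all zero, such that
\begin{equation}\label{regev}
\sum_{\sigma\in S_N}\lambda_\sigma\,u_{j_1}z_{\sigma(1),j_1}\,u_{j_2}z_{\sigma(2),j_2}\cdots u_{j_N}z_{\sigma(N),j_N}=0
\end{equation}
for all $z_{i,j}\in L$ and all $j_1,\dots,j_N\in\{1,\dots,r\}$.
\end{lm}

\begin{proof}
Write the $u_j$ as words of length at most $l$ in a finite set $Y\subseteq L$. Fix $j_1,\dots,j_N$, and move all factors $y\in Y$ to the right by the rule $yz=zy+[y,z]$. The product corresponding to $\sigma$ becomes a sum of terms
$$\tilde z_{\sigma(1)}\cdots\tilde z_{\sigma(N)}\,v_0,\qquad \tilde z_i=v_i(z_{i,k_i}),$$
where $1\leq k_i\leq r$ and $v_0,\dots,v_N$ are words in $Y$ of total length at most $lN$. This expansion is formal and does not depend on the elements $z_{i,j}$. The number of possible tuples $\tau=(k_1,\dots,k_N,v_0,\dots,v_N)$ is at most $C^N$, with $C$ independent of $N$.

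The left side of~(\ref{regev}) thus equals $\sum_\tau g_\tau(\tilde z_1,\dots,\tilde z_N)v_0$. Here each $g_\tau$ is a multilinear associative polynomial whose coefficients are linear forms in the $\lambda_\sigma$. Require every $g_\tau$ to vanish on $L$, for every choice of $j_1,\dots,j_N$. This imposes at most $r^NC^Nc_{N+1}$ linear conditions on $N!$ unknowns. By Lemma~\ref{codim} there is a nonzero solution for large $N$.
\end{proof}

\begin{cor}\label{pi}
For $u_1,\dots,u_r$ as above, some nonzero multilinear associative polynomial vanishes on the subspace $u_1L+\dots+u_rL$ of $A$.
\end{cor}

\begin{proof}
Sum~(\ref{regev}) over all $j_1,\dots,j_N$.
\end{proof}

\begin{cor}\label{ore}
For every $r\geq1$ there is an $N$ with the following property. For any $z_{i,j}\in L$ the system
$$\sum_{i=1}^N[z_{i,j},m_i]=0\qquad(j=1,\dots,r)$$
has a nonzero solution $(m_1,\dots,m_N)$ with entries in $L$.
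\end{cor}

\begin{proof}
Take $N$ and $\lambda_\sigma$ from Lemma~\ref{count} for $u_1=\dots=u_r=1$, and suppose that the system has only the zero solution. Apply~(\ref{regev}) to a nonzero $m\in L$ and group the terms according to $\sigma(1)$. As $j_1$ is arbitrary, we get
$$\sum_{\sigma(1)=i}\lambda_\sigma\,\big(z_{\sigma(2),j_2}\cdots z_{\sigma(N),j_N}\big)(m)=0$$
for all $i$ and all $j_2,\dots,j_N$. Next group according to $\sigma(2)$, and so on. After $N$ steps we find $\lambda_\sigma m=0$ for every $\sigma$, a contradiction.
\end{proof}

\section{Sandwich tensors}\label{sn3}
In this section we construct relations in $L\otimes L$ which transfer degree from the first factor to the second.

\subsection{Construction}
Let $\D$ be the span of the operators $1$, $D$, and $DD'$, where $D$ and $D'$ run over the homogeneous derivations of $L$ of positive degree. We call $\sum_i a_i\otimes b_i\in L\otimes L$ a {\it sandwich tensor} if
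\begin{equation}\label{left}
\sum_i[w(a_i),b_i]=0\qquad\text{for all }w\in\D.
\end{equation}
The space of sandwich tensors is denoted by $T$. Using the rule $[a,Db]=D[a,b]-[Da,b]$ repeatedly, we deduce from~(\ref{left}) that also $\sum_i[a_i,w(b_i)]=0$ for all $w\in\D$. For $v,z\in L$ and $w=\ad v\,\ad z$ this says that $\sum_i[a_i,[[b_i,z],v]]=0$. So in $A$ we have
\begin{equation}\label{right}
\sum_i a_i\,[b_i,z]=0\qquad\text{for all }z\in L.
\end{equation}

A multilinear Lie polynomial is an {\it eventual identity} if it vanishes on some tail of $L$. For a nonempty finite set $S$ let $V_S$ be the space of multilinear Lie polynomials in the variables $x_i$, $i\in S$, modulo eventual identities. Its dimension $\bar c_n$ depends only on $n=|S|$. We have $\bar c_1=1$ and $\bar c_n\leq c_n$.

Write $[N]=\{1,\dots,N\}$ and $S^c=[N]\setminus S$. Below $S$ runs over the nonempty proper subsets of $[N]$. The bracket induces linear maps $\beta:V_S\otimes V_{S^c}\to V_{[N]}$.

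\begin{lm}\label{exist}
For some $N\geq2$ there are $t_S\in V_S\otimes V_{S^c}$, not all zero, such that
\begin{equation}\label{cond}
\sum_{S\supseteq Q}\beta(t_S)=0\qquad\text{for every }Q\subseteq[N]\text{ with }|Q|\leq2.
\end{equation}
\end{lm}

\begin{proof}
There are at most $N^2$ sets $Q$. If the lemma is false, then comparing dimensions for $N=2s$ and $|S|=s$ gives $\binom{2s}{s}\bar c_s^{\,2}\leq4s^2\bar c_{2s}$. For $a_n=\bar c_n/n!$ this means that $a_{2s}\geq a_s^2/(4s^2)$. Hence the numbers $\gamma_j=2^{-j}\log_2a_{2^j}$ are defined and satisfy
$$\gamma_0=0,\qquad\gamma_{j+1}\geq\gamma_j-(j+1)2^{-j}.$$
Since $\sum_{j\geq0}(j+1)2^{-j}=4$, we obtain $c_n\geq\bar c_n\geq n!/16^n$ whenever $n$ is a power of $2$. This contradicts Lemma~\ref{codim}.
\end{proof}

Fix such a family. Represent each $t_S$ by a tensor of multilinear polynomials, taking the zero representative if $t_S=0$. Choose $d$ such that the polynomials in~(\ref{cond}) vanish on $L_{\geq d}$.

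\begin{cor}\label{val}
For $z=(z_1,\dots,z_N)$ with $z_i\in L_{\geq d}$, the tensor $\sum_St_S(z)$ belongs to $T$.
\end{cor}

\begin{proof}
Take $w=DD'$ in~(\ref{left}) and expand by the Leibniz rule. Collect the terms in which $D$ falls on $z_i$ and $D'$ falls on $z_j$, where $i=j$ is allowed. They add up to a value on $L_{\geq d}$ of the polynomial~(\ref{cond}) for $Q=\{i,j\}$, which is zero. The cases $w=D$ and $w=1$ correspond to $Q=\{i\}$ and $Q=\emptyset$.
\end{proof}

\subsection{Transfer of degree}
In this subsection we assume that $F$ is algebraically closed, $L$ is not periodic, and no tail of $L$ is abelian.

\begin{lm}\label{transfer}
There are an integer $k$ and homogeneous generators $b_1,\dots,b_l$ of a tail $I$ with the following property. For every homogeneous $x\in L_{\geq k}$ and every $j$,
\begin{equation}\label{red}
x\otimes b_j\equiv\sum_i x_i'\otimes b_i'\pmod T,
\end{equation}
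where $x_i',b_i'$ are homogeneous, $\deg x_i'<\deg x$, and $\deg x_i'+\deg b_i'=\deg x+\deg b_j$.
\end{lm}

\begin{proof}
Let $S$ be maximal under inclusion subject to $t_S\neq0$. We may take the representative of $t_S$ in the form $\sum_{i=1}^sf_i\otimes g_i$, where the $f_i$ are linearly independent in $V_S$ and $g_1\neq0$ in $V_{S^c}$.

The values of $g_1$ on $L_{\geq d}$ span a nonzero graded ideal. Let $I$ be a tail inside it, with homogeneous generators $b_1,\dots,b_l$. Each $b_j$ is a linear combination of values $g_1(X)$, where $X$ is a tuple of homogeneous elements of $L_{\geq d}$ of total degree $\deg b_j$.

Choose $e$ larger than $d$ and all $\deg b_j$. The vectors $(f_1(Z),\dots,f_s(Z))$, where $Z$ runs over the tuples of elements of $L_{\geq e}$, span a graded submodule $M\subseteq L^{\oplus s}$. Its projections are linearly independent, because no nontrivial combination of the $f_i$ is an eventual identity. By Lemma~\ref{dense}(b), there is a $k$ such that $(x,0,\dots,0)\in M$ for all $x\in L_{\geq k}$.

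It follows that for homogeneous $x\in L_{\geq k}$ the tensor $x\otimes b_j$ is a linear combination of tensors $t_S(Z,X)$. Here $X$ is as above, and $Z$ is a tuple of homogeneous elements of $L_{\geq e}$ of total degree $\deg x$. By Corollary~\ref{val},
$$t_S(Z,X)\equiv-\sum_{S'\neq S}t_{S'}(Z,X)\pmod T.$$
If $S'\neq S$ and $t_{S'}\neq0$, then $S'$ omits an element of $S$. So the first factors in $t_{S'}(Z,X)$ omit an entry of $Z$, and their degree is at most $\deg x-e+\deg b_j<\deg x$.
\end{proof}

\begin{thm}\label{rank}
There are integers $k$ and $h_0$ such that
\begin{itemize}
\item[(i)] an operator $w\in\D$ which vanishes on $L_{<k}$ is zero, and
\item[(ii)] $L\,L_{\geq h}=L_{<k}\,L_{\geq h}$ in $A$ for every $h\geq h_0$.
\end{itemize}
\end{thm}

\begin{proof}
Take $k$, $I$, and the $b_j$ from Lemma~\ref{transfer}.

To prove (i), let $x\in L_{\geq k}$ be homogeneous, and assume by induction that $w$ vanishes in all lower degrees. By~(\ref{left}) and~(\ref{red}),
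$$[w(x),b_j]=\sum_i[w(x_i'),b_i']=0$$
for every $j$. Thus $w(x)$ centralizes $I$, and so $w(x)=0$.

For (ii), note that $[I,L]=\sum_j[b_j,L]$ by the Jacobi identity. This ideal contains a tail $L_{\geq h_0}$. Let $x\in L_{\geq k}$ and $m\in L_{\geq h}$ be homogeneous. Then $m$ is a sum of elements $[b_j,z]$ of the same degree, with $z$ homogeneous. By~(\ref{right}) and~(\ref{red}),
$$x\,[b_j,z]=\sum_ix_i'\,[b_i',z],$$
where $\deg x_i'<\deg x$ and $[b_i',z]\in L_{\geq h}$. Induction on $\deg x$ completes the proof.
\end{proof}

\section{Periodicity}\label{sn4}
We now prove that an identity implies periodicity. From here on $F$ has characteristic $p>0$, so that $(\ad x)^{p^i}$ is a derivation for every $x\in L$.

\subsection{Algebras with an abelian tail}

\begin{lm}\label{abelian}
If some tail $I=L_{\geq k}$ is abelian, then $L$ is periodic.
\end{lm}

\begin{proof}
Let $q\geq k$ be a power of $p$, let $x$ be homogeneous, and put $D=(\ad x)^q$. Then $D(L)\subseteq I$, so $D[a,m]=[a,Dm]$ for $a\in L$ and $m\in I$. If $L$ is not periodic, all these operators vanish on $I$.

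Now $I$ is a module over the finite-dimensional algebra $L/I$, and the elements of a homogeneous basis of $L/I$ act nilpotently on it. By the Poincar\'e--Birkhoff--Witt theorem each homogeneous element of $I$ generates a finite-dimensional ideal. This is impossible.
\end{proof}

\subsection{The multiplication algebra}\label{mult}
In this subsection we suppose, aiming at a contradiction, that $F$ is algebraically closed and that $L$ satisfies a nontrivial identity but is not periodic. By Lemma~\ref{abelian} no tail is abelian, so Theorem~\ref{rank} applies. Take $k$ and $h_0$ from that theorem, and let $y_1,\dots,y_r$ be a homogeneous basis of $L_{<k}$.

\begin{lm}\label{power}
For every homogeneous $x\in L$ there are integers $q\geq2$ and $h$ such that $x^qL_{\geq h}\subseteq P_2$.
\end{lm}

\begin{proof}
Let $N$ be given by Corollary~\ref{ore}, and put $D_i=x^{p^i}\in A$ for $i=1,\dots,N$. Applying that corollary to $z_{i,j}=D_i(y_j)$, we find $m_1,\dots,m_N\in L$, not all zero, such that $\sum_im_iD_i$ annihilates every $y_j$. This operator belongs to $\D$, so it is zero by Theorem~\ref{rank}(i). In particular, the space
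$$M=\Big\{(m_1,\dots,m_N):\ \sum_im_iD_i\in P_2\Big\}\subseteq\bigoplus_iL(p^i\deg x)$$
is nonzero. It is graded. It is also a submodule, since for $a\in L$ we have $[a,P_2]\subseteq P_2$, $[a,D_i]\in L$, and
$$\sum_i[a,m_i]D_i=\Big[a,\sum_im_iD_i\Big]-\sum_im_i[a,D_i].$$

Discard the summands onto which $M$ projects trivially. By Lemma~\ref{dense}(a), $M$ contains a tail of each remaining summand. So $L_{\geq h}D_i\subseteq P_2$ for some $i$ and $h$. As $[D_i,L]\subseteq L$, the lemma holds with $q=p^i$.
\end{proof}

Choose $q_j\geq2$ and a common $h\geq h_0$ such that $y_j^{q_j}L_{\geq h}\subseteq P_2$ for all $j$. Put
$$n=\sum_j(q_j-1),\qquad K=(n+2)h,\qquad W=P_{n+1}\cap A_{\geq K}.$$
For a multi-index $\alpha$ we write $y^\alpha=y_1^{\alpha_1}\cdots y_r^{\alpha_r}$.

\begin{lm}\label{ideal}
The space $W$ is a graded ideal of $A$, and $W\subseteq\sum_{|\alpha|\leq n}y^\alpha L$.
\end{lm}

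\begin{proof}
Let $0\leq s\leq n+1$, and consider a product of $s+1$ homogeneous elements of $L$ of total degree at least $K$. One of the factors lies in $L_{\geq h}$. Working modulo $P_s$, we put this factor last. Then we bring each of the other factors in turn next to the last one and apply Theorem~\ref{rank}(ii). All these steps preserve the total degree. Hence
\begin{equation}\label{span}
P_{s+1}\cap A_{\geq K}\subseteq\sum_{|\alpha|=s}y^\alpha L_{\geq h}+(P_s\cap A_{\geq K}).
\end{equation}
Since $P_0\cap A_{\geq K}=0$, the cases $s\leq n$ give the stated inclusion.

Now let $|\alpha|=s=n+1$. Then $\alpha_j\geq q_j$ for some $j$, and therefore
$$y^\alpha L_{\geq h}\subseteq P_{s-q_j}\,y_j^{q_j}L_{\geq h}+P_s\subseteq P_{s-q_j+2}+P_s=P_s.$$
So~(\ref{span}) shows that $P_{n+2}\cap A_{\geq K}=W$. Thus $LW+WL\subseteq W$.
\end{proof}

By Lemma~\ref{ideal} and Corollary~\ref{pi}, the ideal $W$ satisfies a nontrivial multilinear identity. It contains the tail $L_{\geq K}$, whose centralizer is zero, so $W(m)\neq0$ for $m\neq0$. Lemma~\ref{kap} now shows that $L$ is periodic. This is the desired contradiction.

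\subsection{Arbitrary fields}
We use a standard reduction (compare~\cite[Section~3]{Z2}).

\begin{lm}\label{quot}
A finitely generated infinite-dimensional graded Lie algebra $H$ has a just infinite graded quotient.
\end{lm}

\begin{proof}
If $H$ is generated in degrees at most $g$, then the ideal $H_{\geq k}$ is generated by $H_k+\dots+H_{k+g-1}$. So every graded ideal of finite codimension is finitely generated as an ideal. By Zorn's lemma there is a maximal graded ideal of infinite codimension.
\end{proof}

\begin{thm}\label{main}
A just infinite graded Lie algebra $L$ over a field of positive characteristic which satisfies a nontrivial identity is periodic.
\end{thm}

\begin{proof}
For an algebraically closed field this was shown in Section~\ref{mult}. In general let $\bar F$ be the algebraic closure of $F$. The algebra $L$ is nonabelian, hence finitely generated, and so $L\otimes\bar F$ has a just infinite quotient $\bar L$. It inherits the multilinear identities of $L$ and is therefore periodic. The image of $L$ spans $\bar L$, so it is infinite-dimensional and the map $L\to\bar L$ is injective.

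By Lemma~\ref{schur}(iii) some tail $\bar L_{\geq k}$ is a free $\bar F[\theta]$-module of finite rank $\rho$, and the multiplications of $\bar L$ act on it $\bar F[\theta]$-linearly. Hence all values on $A$ of the standard polynomial of degree $\rho^2+1$ annihilate $L_{\geq k}$. Since $L$ has zero center, Lemma~\ref{kap} applies to $W=A_{\geq1}$. Thus $L$ is periodic.
\end{proof}

\begin{proof}[Proof of Theorem A]
Theorem~\ref{main} shows that (i) implies (ii), and Lemma~\ref{schur}(iii) shows that (ii) implies (iii).

Assume (iii). The finite-dimensional algebra $\s$ satisfies a nontrivial multilinear identity $f$, and so does $L_{\geq k}$. Substitute for the variables of $f$ multilinear commutators of length $k$ in disjoint sets of variables. The result is a nontrivial identity of $L$.
\end{proof}

\begin{rem}{\rm
Theorem~A fails in characteristic zero. The algebra with basis $e_1,e_2,\dots$ and product $[e_i,e_j]=(j-i)e_{i+j}$ is just infinite and satisfies the standard Lie identity of degree five. It is not periodic, since $\theta(e_i)$ would have to commute with $e_i$. The identity cannot be replaced by a bound on $\dim L_n$ either: in positive characteristic there are nonperiodic graded Lie algebras of maximal class~\cite{CMN}.}
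\end{rem}

\section{Finite-dimensional quotients}\label{sn5}
Finally, we pass from just infinite algebras to arbitrary finitely generated graded algebras with an identity.

\begin{proof}[Proof of Theorem B]
A finite-dimensional graded Lie algebra is nilpotent, so $L$ is infinite-dimensional. By Lemma~\ref{quot} we may assume that $L$ is just infinite. It is then periodic by Theorem~A.

Take $\theta$ and $I$ as in Lemma~\ref{schur}(iii). The algebra $H=L/(\theta-1)I$ is finite-dimensional, and $\s=I/(\theta-1)I$ is a nonzero ideal of $H$. The nonzero graded ideal $[L,I]$ contains $\theta^jI$ for large $j$, and $\theta^jI$ maps onto $\s$. Therefore $[H,\s]=\s$, and $H$ is not nilpotent.
\end{proof}

As a special case we recover Zelmanov's theorem in positive characteristic, without Jordan algebras.

\begin{cor}[Zelmanov~\cite{Z2}]
Let $H$ be a finitely generated Lie algebra of positive characteristic with a nontrivial identity. If every commutator in the generators, including the generators themselves, is ad-nilpotent, then $H$ is nilpotent.
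\end{cor}

\begin{proof}
For each such commutator $c$ choose $n(c)$ with $(\ad c)^{n(c)}=0$ on $H$. Let $L$ be the Lie algebra on the same generators defined by a nontrivial multilinear identity of $H$ and by the relations $(\ad c)^{n(c)}=0$. It is graded by length and maps onto $H$.

Every finite-dimensional quotient of $L$ is spanned by a set of ad-nilpotent elements which is closed under the bracket. Such an algebra is nilpotent by Jacobson's theorem on weakly closed sets~\cite[Chapter~II]{J}. By Theorem~B the algebra $L$ is nilpotent, and hence so is $H$.
\end{proof}

\end{document}
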